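\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Pb}{\mathbf{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Def}{Def}

\begin{document}

\title[Eulerian chaos for the 2D Navier--Stokes equations]{Eulerian chaos for the 2D Navier--Stokes equations with time-periodic forcing and white noise}
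\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the untruncated Navier--Stokes equations on the two-dimensional torus can be chaotic, with or without noise, at every viscosity. Using a smooth time-periodic force in a fixed finite set of Fourier modes, we approximate any orientation-preserving diffeomorphism of the plane by the period map of the equations. This produces an open trapping region in which every solution has a positive Lyapunov exponent. We then add a small white-in-time noise acting on all modes. For a suitable time-periodic force, every infinitesimal perturbation of every initial velocity grows exponentially with probability one, at a rate that does not depend on the noise amplitude. In particular, the top Lyapunov exponent of the periodic invariant measure is positive.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

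This paper concerns sensitive dependence on the initial velocity for the incompressible Navier--Stokes equations on $\T^2=(\R/2\pi\Z)^2$, driven by a time-periodic force and a white noise:
\begin{equation}\label{NS}
du+\big(\nu Au+B(u,u)\big)dt=f(t)\,dt+\eps\,dW(t),\qquad u(0)=u_0 .
\end{equation}
The state space $H$ consists of the real, square integrable, divergence-free vector fields of mean zero. Its norm is $|\cdot|$ and its inner product is $\langle\cdot,\cdot\rangle$. We write $A=-\Delta$ and $B(u,v)=\mathcal L(u\cdot\nabla v)$, where $\mathcal L$ is the orthogonal projection onto $H$. The space $H_s$ is the domain of $A^{s/2}$, with norm $\|u\|_s=|A^{s/2}u|$. The noise is $W=\sum_k\sigma_kW_kh_k$, where $\{h_k\}_{k\in\Z^2\setminus\{0\}}$ is the real orthonormal trigonometric basis of $H$ and the $W_k$ are independent Brownian motions. We assume that, for some $c,\alpha>0$,
\begin{equation}\label{noise}
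\sum_k|k|^4\sigma_k^2<\infty,\qquad |\sigma_k|\ge c|k|^{-\alpha}\quad\text{for all }k .
\end{equation}
For example, $\sigma_k=|k|^{-\alpha}$ is allowed for any $\alpha>3$.

Put $Q(u,v)=B(u,v)+B(v,u)$. An infinitesimal perturbation of a solution obeys
\begin{equation}\label{lin}
\partial_t\xi+\nu A\xi+Q(u,\xi)=0 .
\end{equation}
We denote the propagator of \eqref{lin} by $J_{s,t}$ and set $J_t=J_{0,t}$. The system has {\bf Eulerian chaos} if $\|J_t\|$ grows exponentially along typical solutions. The word typical matters. An unstable equilibrium or a horseshoe gives exponential growth on a thin set of solutions only. We ask for growth on an open set of initial data when $\eps=0$, and for almost sure growth when $\eps>0$.

Ruelle and Takens \cite{RT71} proposed that viscous flows behave in this way. To our knowledge, it has not been proved for the full Navier--Stokes equations with any periodic force, nor for any uniquely ergodic white-noise forcing of them. See \cite{BBP23} for a discussion of the stochastic problem. We answer both existence questions.

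\medskip
\noindent{\bf Main Theorem.} {\it For every $\nu>0$ there are $T_0>1$ and a smooth $T_0$-periodic force $f_0$, containing only Fourier modes with $|k|\le5$, with the following properties.
\begin{enumerate}
\item Let $\eps=0$ and $f=f_0$. There is a nonempty bounded open set $\cU\subset H$ whose closure is mapped into $\cU$ by the period map, and
\[
\liminf_{t\to\infty}\frac1t\log\|J_t\|\ge\frac{\log3}{T_0}\qquad\text{for every }u_0\in\cU .
\]
This persists under all sufficiently small bounded perturbations of the force.
\item Assume \eqref{noise}. For every sufficiently small $\eps>0$ there is a smooth time-periodic force $f$, obtained by switching $f_0$ off during some of its periods, such that for every $u_0\in H$ and every $\xi\in H\setminus\{0\}$,
\[
\liminf_{t\to\infty}\frac1t\log|J_t\xi|\ge\frac1{2T_0}\qquad\text{almost surely.}
\]
In particular, every periodic invariant measure has a positive top Lyapunov exponent.
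\end{enumerate}}
\medskip

Part (1) follows from a more general fact. After rescaling, the period map can be made $C^1$-close to any prescribed orientation-preserving diffeomorphism of the plane (Theorem \ref{univ}).

These are existence results, and the force is constructed for the purpose. We do not prove the stronger conjecture that a given forcing produces chaos at all small viscosities. We do not treat steady forces or $f=0$. In part (2) the size of $f$ is independent of $\eps$, but its period is not, and the noise acts on all modes.

Rigorous Eulerian chaos is known for related models. Bedrossian, Blumenthal and Punshon-Smith \cite{BBP22a} developed a method for lower bounds on Lyapunov exponents of weakly damped stochastic differential equations. Bedrossian and Punshon-Smith \cite{BP24} applied it to Galerkin truncations of the stochastic Navier--Stokes equations. For the full equations, chaos is known for the motion of fluid particles \cite{BBP22b}. This is a different property, which also occurs when the velocity dynamics is linear. For \eqref{lin} itself, Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY}, building on \cite{HR}, proved that the top exponent is larger than $-\infty$. Unique ergodicity of the associated projective process is the subject of the recent papers \cite{LLL26,PR26}. As far as we know, none of these results gives a positive exponent for \eqref{lin}.

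On the deterministic side, Lu, Wang and Young \cite{LWY13} obtained strange attractors for periodically kicked parabolic equations near a suitable Hopf bifurcation. Prescribed finite-dimensional dynamics has been realized in reaction--diffusion equations \cite{Pol02}, in a Boussinesq model \cite{Vak21}, and in the Euler equations on manifolds of high dimension \cite{TdL22}. Theorem \ref{univ} is a realization theorem of this kind for the Navier--Stokes equations on the standard torus.

The long-time statistics of \eqref{NS} are much better understood. Unique ergodicity and mixing were proved by Hairer and Mattingly \cite{HM06,HM08} for degenerate noise. With a periodic force they were proved by Da Prato and Debussche \cite{DD08} for nondegenerate noise and by Liu and Lu \cite{LL21,LL22} for degenerate noise. Such results describe the law of a solution. They do not decide whether two solutions driven by the same noise approach each other, as they do at large viscosity \cite{Mat99,LL21}.

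Our proof of part (2) shares its time-periodic setting and part of its outline with \cite{LL21}. That paper observes the equation at multiples of the period and runs the Harris-type scheme of \cite{HM08} with estimates that are uniform over the translates of the force. A Lyapunov structure controls large scales, and a weak irreducibility comes from an attracting state of the deterministic equation. We prove analogues of these two properties for the pair formed by the velocity and its tangent direction, with a cone of expanding directions as the accessible set. Our estimates are also uniform in the force. We may therefore switch the force off from time to time. During these pauses the state of rest attracts every solution, and so the noise cannot leave the system in some other, nonchaotic, attractor.

The main obstacle is that white noise occasionally pushes the tangent vector out of the cone. In infinite dimensions the vector may then move to high frequencies, where it decays arbitrarily fast. We control this by the Dirichlet quotient \cite{BT73}, and by the observation of \cite{HR,HPRY} that noise makes high frequencies unstable. Lemma \ref{descent} gives a short form of this instability with explicit dependence on $\eps$. We then show that a return to the cone takes time $e^{o(\eps^{-2})}$, whereas an exit takes time of order $e^{c\eps^{-2}}$. The use of noise to restore a cone condition goes back, in finite dimensions, to works such as \cite{BXY17}.

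Part (1) uses three classical tools. Short and strong forces, as in the control theory of Agrachev and Sarychev \cite{AS06}, realize linearized Euler flows. Free decay projects solutions onto the lowest modes, by the asymptotics of Foias and Saut \cite{FS87}. The instability of a Kolmogorov flow \cite{MS61,BFY99} amplifies the result. Together they give an exact projection onto a plane. On that plane, the available motions generate all polynomial vector fields.

\section{Preliminaries and main results}

\subsection{Notation and standard facts}
For $k\in\Z^2\setminus\{0\}$ let $e_k$ be the complex divergence-free field with vorticity $e^{ik\cdot x}$. Then $\bar e_k=e_{-k}$ and $|e_k|=2\pi/|k|$. We write $u=\sum\hat u_ke_k$ and $k\wedge j=k_1j_2-k_2j_1$. The vorticity equation gives
\begin{equation}\label{coef}
Q(e_k,e_j)=c(k,j)\,e_{k+j},\qquad c(k,j)=(k\wedge j)\big(|k|^{-2}-|j|^{-2}\big).
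\end{equation}
With $\Def\psi=\frac12(\nabla\psi+\nabla\psi^T)$, integration by parts and Sobolev embedding give
\begin{equation}\label{Qest}
\langle Q(h,v),\psi\rangle=-2\int_{\T^2}h\cdot(\Def\psi)v\,dx,\qquad |Q(u,v)|\le C\|u\|_{3/2}\|v\|_1 .
\end{equation}
We identify $\C$ with $\R^2$ and set
\[
\Pi u=\hat u_{(1,0)}\in\C,\qquad \iota(z)=ze_{(1,0)}+\bar ze_{(-1,0)} .
\]
A force on $[0,T]$ is {\bf admissible} if it is smooth, has compact support in $(0,T)$, and contains only modes with $|k|\le5$. We write $S_t$ for the flow of \eqref{NS} with $f=0$ and $\eps=0$.

We use the following standard facts for smooth $f$; see \cite{CF88,KS12}.
\begin{enumerate}
\item[(F1)] If $\eps W$ is replaced by a path $\Gamma\in C([0,T];H_2)$ with $\Gamma(0)=0$, then \eqref{NS} has a unique solution. It is a smooth function of $(u_0,\Gamma)$, with derivatives bounded on bounded sets. For $t>0$, both $u(t)$ and $J_t\xi$ lie in $H_1$. If $\|u_0\|_1$ and $\sup_t\|\Gamma\|_2$ are bounded, so are $\sup_{t\le T}\|u\|_1$ and $\int_0^T\|u\|_2^2dt$.
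\item[(F2)] If $\Gamma=0$, then $u(t)$ and $J_t\xi$ are smooth for $t>0$. We have $|S_tu|\le e^{-\nu t}|u|$, and $S_1:H\to H_2$ is smooth with derivatives bounded on bounded sets.
\item[(F3)] For $t>0$ the fields $S_tu$ and $DS_t(u)\xi$ are real analytic in $x$. This is the Gevrey estimate of \cite{FT89}, applied to the equation and to its linearization.
\end{enumerate}
Constants $c,C$ may change from line to line. They never depend on $\eps$.

\subsection{Main results}
Given an admissible force $f_0$ on $[0,T_0]$, we extend it periodically. We denote by $P$ the period map $u(0)\mapsto u(T_0)$ of \eqref{NS} with $f=f_0$ and $\eps=0$.

\begin{theorem}[Universality]\label{univ}
There is a real-linear map $I:\C\to H$ with $\Pi I=\id$ and the following property. Let $\nu,r,\delta>0$, and let $\Phi$ be an orientation-preserving $C^\infty$ diffeomorphism of $\C$. Then there are $\eta>0$, $T_0>1$ and an admissible force $f_0$ on $[0,T_0]$, vanishing on $[0,1]$, such that
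\[
\sup_{|v|\le r}\Big(\big|\eta^{-1}P(\eta v)-I\Phi(\Pi v)\big|+\big\|DP(\eta v)-I\,D\Phi(\Pi v)\,\Pi\big\|\Big)<\delta .
\]
\end{theorem}

\begin{theorem}[Deterministic chaos]\label{cones}
Let $\nu>0$. There are an admissible force $f_0$ on some $[0,T_0]$, vanishing on $[0,1]$, a bounded open neighbourhood $\cU$ of $0$ in $H$, a number $\varrho>0$, and seminorms $a_u,b_u$ on $H$, $u\in\overline\cU$, with the following properties.
\begin{enumerate}
\item $a_u(\xi)$ and $b_u(\xi)$ are continuous in $(u,\xi)$, and $a_u+b_u$ is equivalent to $|\cdot|$ uniformly in $u$. The cone $\cC_u=\{\xi:b_u(\xi)<a_u(\xi)\}$ is nonempty.
\item Every $C^1$ map $F$ with $\|F-P\|_{C^1(\overline\cU)}\le\varrho$ maps $\overline\cU$ into $\cU$, and for $u\in\overline\cU$, $\xi\in H$,
\begin{equation}\label{coneineq}
a_{F(u)}(DF(u)\xi)\ge4a_u(\xi)-b_u(\xi),\qquad b_{F(u)}(DF(u)\xi)\le\tfrac14\big(a_u(\xi)+b_u(\xi)\big).
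\end{equation}
\end{enumerate}
\end{theorem}

By \eqref{coneineq}, each such $F$ maps cones into cones and multiplies $a_u$ by at least $3$ on them. This applies to compositions of different maps $F$, so (F1) yields part (1) of the Main Theorem. Since $P$ is compact, $\bigcap_nP^n(\overline\cU)$ is a compact attracting set, and it contains no linearly stable periodic orbit. Both theorems are proved in Section \ref{secdet}.

Part (2) of the Main Theorem is the following statement, proved in Section \ref{secsto}.

\begin{theorem}[Stochastic chaos]\label{stoch}
Let $f_0,T_0$ be as in Theorem \ref{cones} and assume \eqref{noise}. There are $\gamma,\eps_0>0$ such that the following holds for $0<\eps\le\eps_0$. Put $n=\lceil e^{\gamma/\eps^2}\rceil$ and $m=\lceil\sqrt n\,\rceil$. Let $f$ be the $(m+n)T_0$-periodic force equal to $0$ on $[0,mT_0]$ and to $f_0$ on $[mT_0,(m+n)T_0]$. Then for every $u_0\in H$ and $\xi\in H\setminus\{0\}$,
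\[
\liminf_{t\to\infty}\frac1t\log|J_t\xi|\ge\frac1{2T_0}\qquad\text{almost surely.}
\]
\end{theorem}

The proof does not use uniqueness of the periodic invariant measure. For that property we refer to \cite{DD08}.

\section{Planar dynamics in the period map: universality and chaos}\label{secdet}

We first deduce Theorem \ref{cones} from Theorem \ref{univ}. Subsection \ref{subproj} constructs the projection onto a plane, and Subsection \ref{subuniv} proves Theorem \ref{univ}.

\subsection{Chaos by universality}
\begin{proof}[Proof of Theorem \ref{cones}]
There is a smooth diffeomorphism $\Phi$ of the plane with a compact hyperbolic attractor whose stable and unstable bundles are one-dimensional. This is the Plykin attractor \cite{Ply74}; see also \cite[Section 17.2]{KH95}. We translate it so that it contains $0$. Extend the hyperbolic splitting continuously to a neighbourhood, and let $\alpha_z(\zeta)$ and $\beta_z(\zeta)$ be the lengths of the unstable and stable components of a vector $\zeta$ at $z$. Replace $\Phi$ by a large even iterate. Then $\Phi$ preserves orientation, and on the attractor
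\[
\alpha_{\Phi(z)}(D\Phi(z)\zeta)\ge5\alpha_z(\zeta),\qquad \beta_{\Phi(z)}(D\Phi(z)\zeta)\le\tfrac18\beta_z(\zeta).
\]
An attractor has arbitrarily small open neighbourhoods $N$ with $\Phi(\overline N)\subset N$. Choose one on whose closure both inequalities hold up to an error $\frac1{100}(\alpha_z+\beta_z)(\zeta)$.

Let $\cU_1=\{v:\Pi v\in N,\ |v-I\Pi v|<1\}$, and set
\[
a_v(\xi)=\alpha_{\Pi v}(\Pi\xi),\qquad b_v(\xi)=\beta_{\Pi v}(\Pi\xi)+|\xi-I\Pi\xi| .
\]
The map $I\Phi\Pi$ sends $\overline{\cU_1}$ to a compact subset of $\cU_1$, and its derivative takes values in the range of $I$. It therefore satisfies \eqref{coneineq} with a margin $\frac1{10}(a_v+b_v)(\xi)$. By uniform continuity, every map sufficiently $C^1$-close to it sends $\overline{\cU_1}$ into $\cU_1$ and satisfies \eqref{coneineq}. Apply Theorem \ref{univ} on a ball containing $\cU_1$, take $\cU=\eta\,\cU_1$, and attach the seminorms $a_v,b_v$ to the point $u=\eta v$.
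\end{proof}

\subsection{Realizable maps and the projection onto a plane}\label{subproj}
Let $\cS_0$ be the set of all maps $u(0)\mapsto u(T)$ generated by \eqref{NS} with $\eps=0$, some $T>0$ and some admissible force. Concatenation of forces makes $\cS_0$ a semigroup. We give the $C^1$ maps $F:H\to H$ the topology of uniform convergence of $(u,\xi)\mapsto(F(u),DF(u)\xi)$ on compact subsets of $H\times H$. Let $\cS$ be the closure of $\cS_0$. Composition is continuous in each factor separately, so $\cS$ is a closed semigroup. It contains $S_t$ for $t>0$.

For a real trigonometric polynomial $g\in H$, let $U_g$ be the time-one map of the linear equation $\partial_sv+Q(g,v)=0$. It is bounded on $H$ and preserves smooth fields. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{fast}
If $g$ contains only modes with $|k|^2\le5$, then $U_g\in\cS$. For every $b\in\C$, the translation $u\mapsto u+\iota(b)$ belongs to $\cS$.
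\end{lemma}

\begin{lemma}\label{decay}
There is a smooth map $\pi$ from $H$ to the span of the modes $|k|=1$ such that
\begin{equation}\label{asym}
e^{\nu t}S_tu=\pi(u)+O\big((1+t)e^{-\nu t}\big)\qquad(t\to\infty)
\end{equation}
in $C^1$ on bounded subsets of $H$. The map $R=\Pi\circ\pi:H\to\C$ satisfies $R\circ S_t=e^{-\nu t}R$ and $R(u)=\Pi u+R_2(u,u)+O(|u|^3)$, where
\begin{equation}\label{R2}
R_2(u,v)=-\frac1{2\nu}\sum_{j+l=(1,0)}\frac{c(j,l)}{|j|^2+|l|^2-1}\,\hat u_j\hat v_l .
\end{equation}
\end{lemma}

For amplification we use the shear flow $g_*=(-2\sin2x_2,0)=2(e_{(0,2)}+e_{(0,-2)})$. It is essential that the growth rate $\mu$ below exceeds half of the rate $2$ allowed by the energy estimate.

\begin{lemma}\label{unstable}
We have $\|U_{sg_*}\|\le e^{2s}$ for $s\ge0$, and $U_{sg_*}e_{(0,\pm1)}=e_{(0,\pm1)}$. There are $\mu>1$, $a>0$ and a smooth field $\varphi=\sum_{n\in\Z}\varphi_ne_{(1,2n)}$ with $\varphi_0=1$ such that
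\[
U_{sg_*}e_{(1,0)}=ae^{\mu s}\varphi+O(1)\quad\text{in norm, as }s\to\infty .
\]
\end{lemma}

\begin{proof}
The first claim follows from $|\langle Q(g_*,v),v\rangle|=|\int4\cos(2x_2)v_1v_2|\le2|v|^2$. The second follows from \eqref{coef}. For $v=\sum v_ne_{(1,2n)}$, the equation $\partial_sv+Q(g_*,v)=0$ reads
\[
\dot v_n=d_{n-1}v_{n-1}-d_{n+1}v_{n+1},\qquad d_n=\frac{4n^2-3}{4n^2+1}.
\]
Here $d_0=-3$, $d_{\pm1}=\frac15$, and $\frac15\le d_n<1$ for $n\ne0$. We work with real sequences in $\ell^2$, whose norm dominates the norm of the corresponding field up to a constant.

For $\mu\in[1,2]$ define $\rho_n(\mu)>0$, $n\ge1$, by the continued fraction $\rho_n=1/(\mu/d_n+\rho_{n+1})$. For it and its truncations we have $\rho_n\le d_n$ and $\rho_n\rho_{n+1}\le\frac12$. Hence it converges uniformly and is continuous in $\mu$. At $\mu=1$ we have $6\rho_1=6/(5+\rho_2)>1$. At $\mu=2$ we have $6\rho_1<1$. So $\mu=6\rho_1(\mu)$ for some $\mu\in(1,2)$.

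Put $y_0=-3$, $y_n=\rho_ny_{n-1}$ and $y_{-n}=(-1)^ny_n$ for $n\ge1$, and let $\varphi_n=y_n/d_n$. Then $\mu\varphi_n=y_{n-1}-y_{n+1}$ for all $n$. For $n\neq0$ this is the recursion for $\rho_n$, and for $n=0$ it is $\mu=6\rho_1$. Thus $\varphi$ is an exponentially decaying eigenvector with eigenvalue $\mu$. The sequence $\varphi^-_n=(-1)^n\varphi_n$ is an eigenvector with eigenvalue $-\mu$.

The form $[v,w]=\sum d_nv_nw_n$ is conserved by the flow. Hence $[\varphi,\varphi]=[\varphi^-,\varphi^-]=0$, and therefore
\[
[\varphi,\varphi^-]=-2\sum_{n\text{ odd}}d_n\varphi_n^2<0 .
\]
The subspace $Z=\{v:[v,\varphi]=[v,\varphi^-]=0\}$ is invariant and complementary to $\operatorname{span}\{\varphi,\varphi^-\}$. For $v\in Z$, the vector $v'=v-v_0\varphi$ has $v'_0=0$. So $\|v'\|_{\ell^2}^2\le5[v',v']=5[v,v]$. Also $v_0=-[v',\varphi^-]/[\varphi,\varphi^-]$. Thus $\|v\|_{\ell^2}^2\le C[v,v]$ on $Z$, and the flow is bounded on $Z$. Finally, the component of $e_{(1,0)}$ along $\varphi$ is $a=-3/[\varphi,\varphi^-]>0$.
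\end{proof}

We define $I(z)=z\varphi+\bar z\bar\varphi$. Then $\Pi I=\id$.

\begin{proposition}\label{proj}
For every $c>0$, the map $u\mapsto cI(R(u))$ belongs to $\cS$.
\end{proposition}

\begin{proof}
Let $t\to\infty$, and define $s$ by $ae^{\mu s}=ce^{\nu t}$. By \eqref{asym} and Lemma \ref{unstable},
\[
U_{sg_*}S_tu=e^{-\nu t}U_{sg_*}\pi(u)+O\big((1+t)e^{2s-2\nu t}\big)=cI(R(u))+O(e^{-\nu t})+O\big((1+t)e^{2s-2\nu t}\big)
\]
in $C^1$ on bounded sets. Since $\mu>1$, the quantity $2s-2\nu t=2\nu(\mu^{-1}-1)t+O(1)$ tends to $-\infty$ linearly.
\end{proof}

\subsection{Proof of universality}\label{subuniv}
Let $\cR$ be the set of $C^1$ maps $\Phi:\C\to\C$ such that, for all $c_1,c_2>0$, the map $u\mapsto I\big(c_1\Phi(c_2R(u))\big)$ belongs to $\cS$. This set is closed in $C^1_{\rm loc}$. It is invariant under multiplication by positive constants on either side, and it contains the identity by Proposition \ref{proj}.

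\begin{lemma}\label{Rsemi}
The set $\cR$ is a semigroup. It contains $R\circ F\circ I$ for every $F\in\cS$, and it contains all translations.
\end{lemma}

\begin{proof}
Since $DR(0)I=\Pi I=\id$, we have $\eta^{-1}R(I(\eta z))\to z$ in $C^1_{\rm loc}$ as $\eta\to0$. Let $\Phi_1,\Phi_2\in\cR$. The maps $I\big(c_1\Phi_1(\eta^{-1}R(\cdot))\big)$ and $I\big(\eta\Phi_2(c_2R(\cdot))\big)$ lie in $\cS$. Their composition tends to $I\big(c_1\Phi_1\circ\Phi_2(c_2R(\cdot))\big)$, so $\Phi_1\circ\Phi_2\in\cR$. The second claim follows by composing $c_1IR$, $F$ and $c_2IR$. By Lemma \ref{fast}, it shows that $z\mapsto\eta^{-1}R(I(\eta z)+\iota(\eta b))$ lies in $\cR$. This map tends to $z\mapsto z+b$.
\end{proof}

Let $\cV$ be the set of polynomial vector fields $X$ on $\C$ for which there are $\Phi_h\in\cR$ with $h^{-1}(\Phi_h-\id)\to X$ in $C^1_{\rm loc}$ as $h\downarrow0$. By composition and a diagonal argument, $\cV$ is a convex cone that contains its polynomial $C^1_{\rm loc}$ limits.

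Let $X\in\cV$. The Euler approximations $(\Phi_{t/N})^N$ converge in $C^1$ to the time-$t$ map of $X$, on any compact set from which the flow exists up to time $t$. Suppose now that $\pm X,\pm Y\in\cV$. On any disc, the group commutator of their flows at time $\sqrt h$ is $\id+h[X,Y]+o(h)$. Another diagonal argument then gives $\pm[X,Y]\in\cV$. Hence
\[
\mathfrak g=\cV\cap(-\cV)
\]
is a Lie algebra. It contains the constant fields and the radial field $z$.

\begin{proposition}\label{lie}
The Lie algebra $\mathfrak g$ contains all polynomial vector fields.
\end{proposition}

\begin{proof}
{\it Step 1: two-jets.} Let $g$ be as in Lemma \ref{fast} and write $Q_g=Q(g,\cdot)$. The smooth map
\[
\Phi_{g,t}(z)=R\big(U_gS_tI(e^{\nu t}z)\big)
\]
belongs to $\cR$ and fixes $0$. By Duhamel's formula, the Taylor expansion of $S_tI(e^{\nu t}z)$ at $z=0$ begins with
\[
e^{\nu t}e^{-\nu tA}Iz-e^{2\nu t}\int_0^te^{-\nu(t-s)A}B\big(e^{-\nu sA}Iz,e^{-\nu sA}Iz\big)ds .
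\]
We have $e^{-\nu sA}Iz=e^{-\nu s}\iota z+O(e^{-5\nu s})$ in $H_2$, and $B(\iota z,\iota z)=0$. So the term $B(\cdot,\cdot)$ is $O(e^{-6\nu s})$. It contains only modes in $(2\Z)^2$, which satisfy $|k|^2\ge4$, so the integral is $O(e^{-4\nu t})$. Hence, as $t\to\infty$, the linear and quadratic parts of $\Phi_{g,t}$ converge to
\begin{equation}\label{jets}
L_g(z)=\Pi U_g\iota z,\qquad q_g(z)=R_2(U_g\iota z,U_g\iota z).
\end{equation}

{\it Step 2: linear fields.} The linear part of $\Phi_{g,t}$ is the limit of $\eta^{-1}\Phi_{g,t}(\eta\,\cdot)$. So it lies in $\cR$, and so does $L_g$. Parallel modes do not interact, hence $\Pi Q_g\iota=0$ and
\[
L_{sg}=\id+\tfrac12s^2\,\Pi Q_g^2\iota+O(s^3).
\]
Thus $\Pi Q_g^2\iota\in\cV$. Take $g=b(e_{(1,1)}+e_{(1,-1)})+\text{c.c.}$ with $b\in\C$. Formula \eqref{coef} gives
\[
\Pi Q_g^2\iota z=\kappa|b|^2z+\tfrac12b^2\bar z
\]
with a real constant $\kappa$. Indeed, the two routes from $e_{(-1,0)}$ to $e_{(1,0)}$, through $e_{(0,1)}$ and through $e_{(0,-1)}$, contribute $b^2/4$ each. It follows that $\mathfrak g$ contains $\bar z$ and $i\bar z$. It also contains their bracket, a nonzero real multiple of $iz$. So $\mathfrak g$ contains all linear fields, and $GL_2^+(\R)\subset\cR$.

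{\it Step 3: a quadratic field.} Suppose that a smooth $\Phi\in\cR$ has the expansion $Lz+q(z)+O(|z|^3)$ with $\det L>0$. For $\eta$ of either sign, the map
\[
\eta^{-1}L^{-1}\Phi(\eta z)=z+\eta L^{-1}q(z)+O(\eta^2)
\]
lies in $\cR$, because $-\id\in GL_2^+(\R)$. So $L^{-1}q\in\mathfrak g$. Apply this to $\Phi_{sg,t}$ with $s$ small and let $t\to\infty$. We get $L_{sg}^{-1}q_{sg}\in\mathfrak g$. By \eqref{R2}, $R_2(\iota z,v)=0$ for every $v$, again because parallel modes do not interact. Therefore
\[
X_g(z):=R_2(Q_g\iota z,Q_g\iota z)=\lim_{s\to0}s^{-2}L_{sg}^{-1}q_{sg}(z)\in\mathfrak g .
\]
Take $g=e_{(0,2)}+e_{(1,-2)}+\text{c.c.}$ Then
\[
Q_g\iota z=\tfrac32z\big(e_{(1,2)}-e_{(1,-2)}\big)+\tfrac85z\big(e_{(0,2)}-e_{(2,-2)}\big)+\text{c.c.}
\]
Exactly three pairs $\{j,l\}$ of these modes add up to $(1,0)$:
\[
\begin{array}{c|c|c}
\{j,l\}&\text{product of coefficients}&c(j,l)/(|j|^2+|l|^2-1)\\ \hline
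\{(1,2),(0,-2)\}&\frac{12}5|z|^2&\frac1{80}\\[2pt]
\{(2,-2),(-1,2)\}&\frac{12}5|z|^2&-\frac1{80}\\[2pt]
\{(1,-2),(0,2)\}&-\frac{12}5z^2&-\frac1{80}
\end{array}
\]
Hence $X_g(z)=-\frac3{100\nu}z^2$, and $z^2\in\mathfrak g$.

{\it Step 4: all degrees.} Under $\mathfrak{sl}_2(\R)$, the homogeneous fields of degree $d\ge1$ split into two nonisomorphic irreducible modules. These are the divergence-free fields and the multiples of the radial field. The field $z^2$ lies in neither, so $\mathfrak g$ contains all quadratic fields. Write $z=x+iy$. For $d\ge3$,
\[
[x^2\partial_x,x^{d-1}\partial_y]=(d-1)x^d\partial_y,\qquad[y^2\partial_y,xy^{d-2}\partial_x]=(d-2)xy^{d-1}\partial_x .
\]
The first field is divergence free and the second is not. Induction on $d$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{univ}]
The diffeomorphisms $\Phi_t(z)=t^{-1}(\Phi(tz)-\Phi(0))+t\Phi(0)$, $0\le t\le1$, form a smooth path from $D\Phi(0)\in GL_2^+(\R)$ to $\Phi$. On a large disc, approximate its generating vector field in $C^2$ by a polynomial field that is piecewise constant in time. Proposition \ref{lie} shows that $\Phi$ is a $C^1_{\rm loc}$ limit of elements of $\cR$. So $\Phi\in\cR$.

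As $\eta\to0$, we have $\eta^{-1}R(\eta v)\to\Pi v$ in $C^1$ on $\{|v|\le r\}$. Fix $\eta$ such that $I\Phi(\eta^{-1}R(\eta v))$ is within $\delta/2$ of $I\Phi(\Pi v)$ in $C^1$ on this ball. The map $G(u)=\eta I\Phi(\eta^{-1}e^\nu R(u))$ belongs to $\cS$, and $G(S_1u)=\eta I\Phi(\eta^{-1}R(u))$. By (F2), the set
\[
\{(S_1u,DS_1(u)\xi):|u|\le\eta r,\ |\xi|\le1\}
\]
is relatively compact in $H\times H$. Choose $F\in\cS_0$ close enough to $G$ on this set. Then $P=F\circ S_1$ has the required properties.
\end{proof}

\section{Recurrence of the tangent direction: the stochastic exponent}\label{secsto}

We prove Theorem \ref{stoch} in Subsection \ref{subpos}, assuming a Lyapunov structure and a weak irreducibility for the pair $(u,\xi)$. These are established in Subsections \ref{sublyap} and \ref{subirr}.

We divide time into blocks $[iT_0,(i+1)T_0]$. A block is {\bf active} if $f=f_0$ on it and {\bf idle} if $f=0$. All estimates are uniform over the possible sequences of blocks. Let $\xi(t)=J_t\xi_0$, and let $u_i,\xi_i,\cF_i$ be the velocity, the tangent vector and the $\sigma$-field of the noise at time $iT_0$. Put
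\[
\Lambda(\xi)=\frac{\|\xi\|_1^2}{|\xi|^2},\qquad\Lambda_i=\Lambda(\xi_i),\qquad X_i=\|u_i\|_1^2,\qquad Z_i=\int_{iT_0}^{(i+1)T_0}\|u\|_2^2\,dt .
\]
By (F1) and Lemma \ref{quot}, we may assume that $u_0\in H_1$ and $\xi_0\in H_1\setminus\{0\}$. Otherwise we start after one period.

Lemma \ref{enst} provides $\vartheta\in(0,1)$, $\kappa_0,c_0>0$ and $\cF_{i+1}$-measurable variables $N_i\ge0$ with
\begin{equation}\label{Xrec}
X_{i+1}+\kappa_0Z_i\le\vartheta X_i+C_0+N_i,\qquad\Pb(N_i>x\mid\cF_i)\le e^{-c_0x/\eps^2}.
\end{equation}
On an idle block, $C_0$ may be replaced by $C\eps^2$. Lemma \ref{quot} gives
\begin{equation}\label{Lrec}
\Lambda_{i+1}\le e^{C_1Z_i}\min_{iT_0\le t\le(i+1)T_0}\Lambda(\xi(t)),\qquad
Y_i:=\sup_{iT_0\le t\le(i+1)T_0}\Big|\log\frac{|\xi(t)|}{|\xi_i|}\Big|\le C\Lambda_ie^{C_1Z_i}.
\end{equation}

Fix $M$ with $\vartheta M+C_0+1\le M$, and define
\[
\cA=\{u\in\cU:\|u\|_1^2\le M\},\qquad\cC=\{(u,\xi):u\in\cU,\ \xi\in\cC_u\}.
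\]
The set $\cC$ is open in $H\times H$. We call block $i$ {\bf calm} if $N_i\le1$ and
\[
\sup_{0\le t\le T_0}\eps\|W(iT_0+t)-W(iT_0)\|_2\le\varrho_0 .
\]
Here $\varrho_0\in(0,1]$ is so small that the solution map of a calm active block is $\varrho$-close to $P$ in $C^1(\overline\cU)$; see (F1). A calm active block therefore preserves $\cA$ and $\cC$. On $\cC$ it multiplies $a_u(\xi)$ by at least $3$. By \eqref{noise}, Fernique's theorem and \eqref{Xrec}, there is $c_*\in(0,1]$ with
\begin{equation}\label{calm}
\Pb(\text{block $i$ is not calm}\mid\cF_i)\le Ce^{-c_*/\eps^2}.
\end{equation}

\subsection{Positivity by recurrence}\label{subpos}

\begin{proposition}[Lyapunov structure]\label{lyap}
There is $\beta>0$ such that $V_i=\Lambda_i^2e^{\beta X_i}$ satisfies, for all small $\eps$ and on every block,
\[
\E[V_{i+1}\mid\cF_i]\le\tfrac12V_i+C\eps^{-4},\qquad\E[Y_i^2\mid\cF_i]\le CV_i .
\]
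\end{proposition}

\begin{proposition}[Weak irreducibility]\label{irred}
For each $\delta\in(0,c_*)$ there is $C_\delta$ such that the following holds for all small $\eps$. Suppose that the blocks are active, $u_0\in\cA$ and $\Lambda_0\le e^{1/\eps^2}$. Then with probability at least $e^{-3\delta/\eps^2}$ we have $(u_i,\xi_i)\in\cC$ for some $i\le C_\delta\log(1/\eps)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{stoch}]
{\it Step 1: the pause.} Consider one period, consisting of $m$ idle blocks followed by $n$ active ones. Assume first that $V_0\le n$. By \eqref{Xrec},
\[
X_m\le\vartheta^m\beta^{-1}\log n+C\eps^2+\sum_{i<m}\vartheta^{m-1-i}N_i .
\]
For $0\le\theta\le c_0/2$ we have $\E[e^{\theta N_i/\eps^2}\mid\cF_i]\le e^{2\theta/c_0}$. So the last sum, multiplied by $c_0/(2\eps^2)$, has exponential moment at most $e^{1/(1-\vartheta)}$. The set $\cA$ contains a ball of $H_1$ centred at $0$. Decreasing $c_*$ if necessary, we obtain for any fixed $\gamma>0$ and all small $\eps$
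\begin{equation}\label{reset}
\Pb(u_m\notin\cA)\le Ce^{-c_*/\eps^2}.
\end{equation}
We now fix $\gamma=c_*/2$ and $\delta=\gamma/10$.

{\it Step 2: entering the cone.} Let $\mathcal G$ be the event that $u_m\in\cA$, that all $n$ active blocks are calm, and that $(u_i,\xi_i)\in\cC$ for some $i\in[m,2m]$. By Proposition \ref{lyap}, $\E\Lambda_i^2\le C\eps^{-4}$ for $i\ge m$. Divide $[m,2m]$ into intervals of length $\ell=\lceil C_\delta\log(1/\eps)\rceil$. At the start of each, apply the Markov property and Proposition \ref{irred} on the event $\{u_i\in\cA,\ \Lambda_i\le n\}$. Together with \eqref{calm} and \eqref{reset}, this gives
\[
\Pb(\mathcal G^c)\le C(n+1)e^{-c_*/\eps^2}+C(m+1)\eps^{-4}n^{-2}+\big(1-e^{-3\delta/\eps^2}\big)^{\lfloor m/\ell\rfloor}.
\]
Since $m\ge e^{5\delta/\eps^2}$, the right side is at most $\eps^6$ for small $\eps$.

{\it Step 3: growth in one period.} Let $\mathcal Y=\log(|\xi_{m+n}|/|\xi_0|)$. On $\mathcal G$ we have $|\xi_{m+n}|\ge c\,3^{n-m}|\xi_{2m}|$. For any $V_0$, Proposition \ref{lyap} gives
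\begin{equation}\label{Ybound}
(\E Y_i^2)^{1/2}\le C\big(2^{-i/2}V_0^{1/2}+\eps^{-2}\big).
\end{equation}
So for $V_0\le n$ and small $\eps$,
\begin{align*}
\E\mathcal Y&\ge\big((n-m)\log3-C\big)\Pb(\mathcal G)-\sum_{i<2m}\E Y_i-\Pb(\mathcal G^c)^{1/2}\sum_{2m\le i<m+n}(\E Y_i^2)^{1/2}\\
&\ge\big((n-m)\log3-C\big)(1-\eps^6)-Cm\eps^{-2}-Cn\eps\ \ge\ n .
\end{align*}
If $V_0>n$, then \eqref{Ybound} gives $\E\mathcal Y\ge-C(V_0^{1/2}+n\eps^{-2})$. In both cases,
\begin{equation}\label{oneperiod}
\E\mathcal Y\ge n-C\sqrt n\,\eps^{-2}V_0^{1/2}.
\end{equation}

{\it Step 4: many periods.} Fix a small $\eps$. Let $\mathcal Y_k$ be the increment of $\log|\xi|$ over the $k$-th period, and let $v_k$ be the value of $V^{1/2}$ at its start. By Proposition \ref{lyap}, both sequences are bounded in $L^2$. Moreover, the conditional mean of $v_{k+1}$ at the start of the $k$-th period is at most $2^{-1/2}v_k+C\eps^{-2}$. The strong law for martingale differences bounded in $L^2$ gives
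\[
\limsup_{N\to\infty}\frac1N\sum_{k<N}v_k\le C\eps^{-2}\quad\text{a.s.}
\]
The same law, with \eqref{oneperiod} and the Markov property, gives
\[
\liminf_{N\to\infty}\frac1N\sum_{k<N}\mathcal Y_k\ge n-C\sqrt n\,\eps^{-4}\ge\frac{m+n}2\quad\text{a.s.}
\]
Finally, $Y_i/i\to0$ almost surely by \eqref{Ybound} and the Borel--Cantelli lemma. This covers the times between multiples of the period.
\end{proof}

\subsection{Descent from high frequencies and the Lyapunov structure}\label{sublyap}
For a force $\phi$ we write $\|\phi\|_*^2=\int\sum_k\sigma_k^{-2}\langle\phi(t),h_k\rangle^2dt$. This is the squared Cameron--Martin norm of the path $\int_0^t\phi$. Let $\cN$ be a standard normal variable.

The first lemma says that every tangent vector can be coupled to one of eight fixed low modes.

\begin{lemma}\label{coerc}
There are $c,C>0$ with the following property. If $|\xi|=1$ and $\|\xi\|_1^2=K$, then there are a basis vector $\psi\in\{h_l:|l|^2\le2\}$ and a unit vector $h\in H$, containing only modes with $|k|\le C\sqrt K$, such that $\langle Q(h,\xi),\psi\rangle\ge c$.
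\end{lemma}

\begin{proof}
Define $p_\psi\in H$ by $\langle p_\psi,h\rangle=\langle Q(h,\xi),\psi\rangle$. Parseval's identity and \eqref{coef} give
\[
\sum_\psi|p_\psi|^2=\sum_j\frac{|\hat\xi_j|^2}{|j|^2}\,w(j),\qquad
w(j)=\sum_{|l|^2\le2,\ l\ne0,j}\left(\frac{(l\wedge j)(2l\cdot j-|l|^2)}{|l|\,|j|\,|l-j|}\right)^2 .
\]
For each $j$, the term with $l=(1,0)$ or the term with $l=(0,1)$ is positive, because $2l\cdot j-1$ is odd. If $j$ is large and has polar angle $\theta$, the terms with $l=(1,0)$ and $l=(1,1)$ add up to $\sin^22\theta+2\cos^22\theta+o(1)$. Hence $\inf w>0$, and $|p_\psi|\ge c$ for some $\psi$. By \eqref{Qest}, $p_\psi=-2\mathcal L((\Def\psi)\xi)$, so $\|p_\psi\|_1\le C\sqrt K$. Let $h$ be the normalized projection of $p_\psi$ onto the modes $|k|\le C\sqrt K$, with $C$ large.
\end{proof}

\begin{lemma}[Descent]\label{descent}
For every $M'>0$ there is $K_0$ such that, if $X_0\le M'$ and $K:=\Lambda_0\ge K_0$, then for all $\eps>0$
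\[
\Pb\Big(\sup_{t\le T_0}\eps\|W(t)\|_2\le1\ \text{ and }\ \min_{t\le T_0}\Lambda(\xi(t))>K^{15/16}\Big)\le\Pb\Big(|\cN|\le\frac1{K\eps}\Big).
\]
\end{lemma}

\begin{proof}
Normalize $|\xi_0|=1$, and take $\psi,h$ from Lemma \ref{coerc}. Constants below may depend on $M'$. Put $t_1=K^{-7/8}$ and $\tau=K^{-2}$. Fix $\chi\in C_c^\infty(0,1)$ with $\chi\ge0$ and $\int\chi=1$, and set
\[
\omega(t)=\chi(t/\tau)h,\qquad\phi=\partial_t\omega+\nu A\omega .
\]
By \eqref{noise}, $\|\phi\|_*\le K^C$. We decompose the noise as
\[
\eps W(t)=\Gamma(t)+a\int_0^t\phi\,ds ,
\]
where $a$ is a centred Gaussian variable of variance $\eps^2/\|\phi\|_*^2$, independent of $\Gamma$. We condition on $\Gamma$. By convexity, the values of $a$ for which $\sup_{t\le T_0}\eps\|W\|_2\le1$ form an interval $\mathcal I$. By (F1), for $a\in\mathcal I$ we have
\begin{equation}\label{apri}
\sup_{t\le T_0}\|u\|_1+Z_0\le C,\qquad\|J_{s,t}\|\le C\quad(0\le s\le t\le T_0).
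\end{equation}

We study $y(a)=\langle\xi(t_1),\psi\rangle$. With $\psi(t)=J_{t,t_1}^*\psi$, we have
\begin{equation}\label{yprime}
y'(a)=-\int_0^{t_1}\big\langle Q(\partial_au(t),\xi(t)),\psi(t)\big\rangle\,dt .
\end{equation}
We estimate the three entries for $a\in\mathcal I$.

First, $\partial_au$ solves \eqref{lin} with source $\phi$ and zero initial value. So $\partial_au-\omega$ solves it with source $-Q(u,\omega)$. By \eqref{Qest} and \eqref{apri},
\[
|\partial_au-\omega|\le C\tau\|h\|_{3/2}\le C\tau K^{3/4}.
\]

Second, the $H_1$ energy estimate for \eqref{lin} gives $\int_0^{T_0}|\partial_t\xi|^2dt\le CK$. Hence $|\xi(t)-\xi_0|\le CK^{-1/2}$ for $t\le\tau$.

Third, by \eqref{Qest},
\[
\psi(t)=e^{-\nu(t_1-t)A}\psi+2\int_t^{t_1}e^{-\nu(s-t)A}\mathcal L\big((\Def\psi(s))u(s)\big)ds .
\]
We have $\|\mathcal L((\Def\psi)u)\|_1\le C\|\psi\|_{5/2}\|u\|_1$, and $e^{-\nu sA}$ has norm at most $Cs^{-3/4}$ from $H_1$ to $H_{5/2}$. So $\|\psi(t)-\psi\|_{5/2}\le Ct_1^{1/4}$ for large $K$.

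By \eqref{Qest}, $|\langle Q(v,w),\psi\rangle|\le C|v||w|\|\psi\|_{5/2}$. Inserting the three estimates in \eqref{yprime}, we find
\[
y'(a)=-\tau\Big(\langle Q(h,\xi_0),\psi\rangle+O\big(K^{-1/2}+t_1^{1/4}+K^{3/4}t_1\big)\Big)\le-c\tau\qquad(a\in\mathcal I)
\]
for large $K$.

On the event in the statement, $a\in\mathcal I$, and Lemma \ref{quot} gives
\[
|y(a)|\le|\xi(t_1)|\le C\exp\big(-\tfrac\nu2K^{15/16}t_1\big)=C\exp\big(-\tfrac\nu2K^{1/16}\big).
\]
So $a$ lies in an interval, determined by $\Gamma$, of length at most $CK^2\exp(-\frac\nu2K^{1/16})$. For large $K$ this length is at most $1/(K\|\phi\|_*)$. Among intervals of a given length, the centred one has the largest Gaussian measure. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{lyap}]
Take $i=0$ and $\beta=2C_1/\kappa_0$. By \eqref{Xrec}, $\E e^{2\beta N_0}\le2$ for small $\eps$. The bound on $\E Y_0^2$ then follows from \eqref{Xrec} and \eqref{Lrec}.

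Let $\mathcal B=\{\min_{t\le T_0}\Lambda(\xi(t))>\Lambda_0^{15/16}\}$. The same two inequalities give
\[
V_1\le\Lambda_0^2\big(\Lambda_0^{-1/8}+1_{\mathcal B}\big)e^{\beta(\vartheta X_0+C_0+N_0)} .
\]
By the Cauchy--Schwarz inequality,
\[
\E V_1\le\sqrt2\,e^{\beta C_0-\beta(1-\vartheta)X_0}\big(\Lambda_0^{-1/8}+\Pb(\mathcal B)^{1/2}\big)V_0 .
\]
Choose $M'$ so large that the factor multiplying $V_0$ is at most $\frac12$ whenever $X_0>M'$. Suppose next that $X_0\le M'$ and $\Lambda_0\ge\eps^{-2}$. Lemma \ref{descent} and \eqref{calm} give $\Pb(\mathcal B)\le\eps+Ce^{-c_*/\eps^2}$, so the factor is again at most $\frac12$ for small $\eps$. In the remaining case $V_0\le C\eps^{-4}$, and hence $\E V_1\le C\eps^{-4}$.
\end{proof}

\subsection{The weak irreducibility}\label{subirr}
We show that an arbitrarily small control steers any tangent vector into the cone. We begin with an algebraic fact.

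\begin{lemma}\label{alg}
Let $\xi,\psi\in H$ be nonzero, with $\xi$ real analytic and $\psi$ smooth. Then
\[
\langle Q(g_2,Q(g_1,\xi)),\psi\rangle\ne0
\]
for some real trigonometric polynomials $g_1,g_2\in H$.
\end{lemma}

\begin{proof}
Suppose not. By bilinearity we may take $g_1=e_k$ and $g_2=e_{p-k}$, for any $p\in\Z^2$ and $k\ne0,p$. With $\psi_l=\int e_l\cdot\psi\,dx$, this gives
\[
\sum_j\hat\xi_j\,c(k,j)\,c(p-k,j+k)\,\psi_{j+p}=0 .
\]
Take $k=Nq$ with $q\in\Z^2\setminus\{0\}$, and put $l=j+p$. As $N\to\infty$,
\[
N^{-1}c(k,j)\to\frac{j\wedge q}{|j|^2},\qquad N^2c(p-k,j+k)\to\frac{2(l\wedge q)(l\cdot q)}{|q|^4}.
\]
Both expressions are bounded by a polynomial in $|j|$, uniformly in $N$. This follows from the expansion when $|j|\le cN$, and it is immediate when $|j|>cN$. Dominated convergence gives
\[
\sum_j\hat\xi_j\frac{j\wedge q}{|j|^2}\,(l\wedge q)(l\cdot q)\,\psi_l=0\qquad\text{for every }p .
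\]
Up to a constant, these sums are the Fourier coefficients of the product of $q\cdot\xi(x)$ with
\[
\Psi_q(x)=\sum_l(l\wedge q)(l\cdot q)\psi_le^{-il\cdot x}.
\]
So the product vanishes identically. For all but at most one direction $q$, the function $q\cdot\xi$ is analytic and nonzero. Hence $\Psi_q=0$ for all these $q$, which forces $\psi=0$.
\end{proof}

\begin{lemma}\label{control}
Let $u_0\in\overline\cU$, $\xi_0\in H\setminus\{0\}$ and $\delta>0$. There is a smooth force $\phi$, supported in $0<t<1$, with $\|\phi\|_*^2\le\delta$, such that for the noiseless equation with force $f_0+\phi$ we have $(u_i,\xi_i)\in\cC$ for some $i$.
\end{lemma}

\begin{proof}
Put $u_1=P(u_0)\in\cU$ and $E^s=\{\xi:DP^i(u_1)\xi\to0\}$. By \eqref{coneineq}, a vector that enters the cone grows without bound. A vector that never enters it has $a\le b$ at every step, so $b$ is at least halved at every step. Thus the complement of the subspace $E^s$ is exactly the set of vectors that eventually enter the cone. This set is open and nonempty. So $E^s$ is a closed proper subspace, and there is $\psi\ne0$ orthogonal to it. It suffices to find a small $\phi$ that leaves $u_1$ unchanged and makes $\langle\xi_1,\psi\rangle\ne0$.

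Let $u(t),\xi(t)$ and $J$ refer to the uncontrolled solution. Let $\omega$ be a finite sum of terms $\chi(t)g$, where $\chi\in C_c^\infty(0,1)$ and $g$ is a trigonometric polynomial. Then $u+s\omega$ solves the equation with the additional force
\[
\phi_s=s\big(\partial_t\omega+\nu A\omega+Q(u,\omega)\big)+s^2B(\omega,\omega),
\]
and it equals $u_1$ at time $T_0$. By (F2), $\phi_s$ is smooth. So $\|\phi_s\|_*\to0$ as $s\to0$ by \eqref{noise}. For the tangent vector along $u+s\omega$, the coefficient of $s^2$ in the Taylor expansion of $\langle\xi_1,\psi\rangle$ is
\[
\mathfrak q(\omega)=\iint_{t'<t}\big\langle Q\big(\omega(t),J_{t',t}Q(\omega(t'),\xi(t'))\big),\psi(t)\big\rangle\,dt'dt,\qquad\psi(t)=J_{t,T_0}^*\psi .
\]
If $\mathfrak q(\omega)\neq0$, then $\langle\xi_1,\psi\rangle\ne0$ for some arbitrarily small $s$, and we are done.

Suppose that $\mathfrak q(\omega)=0$ for every $\omega$. Polarize with $\chi_1g_1$ and $\chi_2g_2$, where the support of $\chi_1$ precedes that of $\chi_2$. Let both supports shrink to $t=\frac12$. We get
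\[
\big\langle Q\big(g_2,Q(g_1,\xi(\tfrac12))\big),\psi(\tfrac12)\big\rangle=0\qquad\text{for all }g_1,g_2 .
\]
The fields $\xi(\frac12)$ and $\psi(\frac12)$ are smooth, and they are nonzero by Lemma \ref{quot}. Since $f_0=0$ on $[0,1]$, the field $\xi(\frac12)$ is analytic by (F3). This contradicts Lemma \ref{alg}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{irred}]
{\it Step 1: reaching a compact set.} Let $K_0$ be given by Lemma \ref{descent} with $M'=M$. Choose $\bar K\ge K_0$ so large that the levels $\bar K_i=\bar K^{(32/31)^i}$ satisfy
\[
\bar K^{1/32}\ge e^{C_1M/\kappa_0},\qquad\sum_{i\ge0}\bar K_i^{-2}\le\delta .
\]
Suppose that $u_0\in\cA$ and $\bar K_{i-1}<\Lambda_0\le\bar K_i$. We have $\Pb(|\cN|>x)\ge ce^{-x^2}$. By Lemma \ref{descent} and \eqref{calm}, the first block is calm and satisfies $\min_t\Lambda(\xi(t))\le\Lambda_0^{15/16}$ with probability at least
\[
c\exp\big(-\bar K_{i-1}^{-2}\eps^{-2}\big)-Ce^{-c_*/\eps^2}\ge\tfrac c2\exp\big(-\bar K_{i-1}^{-2}\eps^{-2}\big).
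\]
Here we used $\delta<c_*$ and took $\eps$ small. On this event $u_1\in\cA$ and $Z_0\le M/\kappa_0$. So \eqref{Lrec} gives $\Lambda_1\le\Lambda_0^{31/32}\le\bar K_{i-1}$.

If $\Lambda_0\le e^{1/\eps^2}$, at most $i_*\le C\log(1/\eps)$ levels have to be crossed. By the Markov property, the chain reaches $\{u\in\cA,\ \Lambda\le\bar K\}$ within $i_*$ steps with probability at least $(c/2)^{i_*}e^{-\delta/\eps^2}$.

{\it Step 2: reaching the cone.} The set
\[
\mathcal K=\{(u,\xi):u\in\overline\cU,\ \|u\|_1^2\le M,\ |\xi|=1,\ \Lambda(\xi)\le\bar K\}
\]
is compact in $H\times H$. At each of its points, take $\phi$ and $i$ from Lemma \ref{control}. Since $\cC$ is open, (F1) shows that the conclusion $(u_i,\xi_i)\in\cC$ persists for nearby initial data and for all noise paths in $\int_0^\cdot\phi+\mathcal O$. Here $\mathcal O$ is a small centred ball of $C([0,iT_0];H_2)$. The Cameron--Martin formula and the symmetry of $\mathcal O$ give
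\[
\Pb\Big(\eps W\in\int_0^\cdot\phi+\mathcal O\Big)\ge e^{-\|\phi\|_*^2/(2\eps^2)}\,\Pb(\eps W\in\mathcal O)\ge e^{-\delta/\eps^2}
\]
for small $\eps$. By a finite covering, from every point of $\mathcal K$ the chain enters $\cC$ within a bounded number of steps, with probability at least $e^{-\delta/\eps^2}$. Combining the two steps gives the proposition, since $(c/2)^{i_*}\ge e^{-\delta/\eps^2}$ for small $\eps$.
\end{proof}

\section{Appendix}

\subsection{Bounds on the solution and its linearization}

\begin{lemma}\label{enst}
The estimate \eqref{Xrec} holds with $\vartheta=e^{-\nu T_0/2}$ and $\kappa_0=\nu\vartheta/2$, where $C_0$ can be taken to be $C(\sup_t|f(t)|^2+\eps^2)$ with the supremum over the block.
\end{lemma}

\begin{proof}
Take $i=0$ and $w(t)=e^{\nu(t-T_0)/2}\in[\vartheta,1]$. On the torus $\langle B(u,u),Au\rangle=0$. It\^o's formula and the inequality $\|u\|_1\le\|u\|_2$ give
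\[
d\big(w\|u\|_1^2\big)\le w\big(-\nu\|u\|_2^2+C|f|^2+C\eps^2\big)dt+d\mathcal M ,
\]
where $\mathcal M$ is a local martingale with $d[\mathcal M]\le C\eps^2w\|u\|_2^2dt$. So for some $c_0>0$,
\[
X_1+\frac\nu2\int_0^{T_0}w\|u\|_2^2dt\le\vartheta X_0+C_0+N_0,\qquad N_0=\sup_{t\le T_0}\Big(\mathcal M_t-\frac{c_0}{2\eps^2}[\mathcal M]_t\Big).
\]
The exponential martingale inequality gives the tail bound for $N_0$.
\end{proof}

\begin{lemma}\label{quot}
Let $u\in L^2(s,t;H_2)$, and let $\xi$ solve \eqref{lin} with $\xi(s)\in H_1\setminus\{0\}$. Then $\xi$ does not vanish on $[s,t]$, and $\Lambda=\Lambda(\xi)$ satisfies
\[
\Lambda'\le C_1\|u\|_2^2\,\Lambda,\qquad-\tfrac{3\nu}2\Lambda-C\|u\|_2^2\le(\log|\xi|)'\le-\tfrac\nu2\Lambda+C\|u\|_2^2 .
\]
The same holds for the adjoint equation in reversed time.
\end{lemma}

\begin{proof}
This is the argument of \cite{BT73}. In both cases $\partial_t\xi+\nu A\xi=G$, with $|G|\le C\|u\|_2\|\xi\|_1$ by \eqref{Qest}. As long as $\xi\ne0$,
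\[
\tfrac12\Lambda'=\frac{-\nu|(A-\Lambda)\xi|^2+\langle G,(A-\Lambda)\xi\rangle}{|\xi|^2}\le\frac{|G|^2}{4\nu|\xi|^2},\qquad
\big|(\log|\xi|)'+\nu\Lambda\big|\le C\|u\|_2\Lambda^{1/2}.
\]
These give the stated inequalities. They also bound $\log|\xi|$ from below, so $\xi$ cannot reach $0$.
\end{proof}

\subsection{Proof of Lemma \ref{fast}}
Fix $\theta\in C_c^\infty(0,1)$ with $\int\theta=1$. On $[0,\delta]$ define
\[
\Omega(t)=\delta^{-1}\theta(t/\delta)g\qquad\text{or}\qquad\Omega(t)=e^{-\nu(t-\delta)}\iota(b)\int_0^{t/\delta}\theta ,
\]
according to the map we wish to realize. In both cases the force $f=\partial_t\Omega+\nu A\Omega+B(\Omega,\Omega)$ is admissible. We have $\Omega(0)=0$, and $\Omega(\delta)$ equals $0$ or $\iota(b)$ respectively. In the time $s=t/\delta$, the field $v=u-\Omega$ solves
\[
\partial_sv+Q(g_\delta,v)+\delta\big(\nu Av+B(v,v)\big)=0,\qquad g_\delta(s)=\delta\,\Omega(\delta s).
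\]
As $\delta\to0$, $g_\delta$ converges smoothly to $g_0=\theta(s)g$ or to $g_0=0$. We must show that $v(1)$ and its derivative with respect to $v(0)$ converge to the time-one map of $\partial_sy+Q(g_0,y)=0$.

The energy estimate gives $|v|^2+\delta\nu\int_0^1\|v\|_1^2ds\le C|v(0)|^2$. Let $y$ be a smooth solution of the limit equation. Using $\langle B(v,v)-B(y,y),v-y\rangle=\langle B(v-y,y),v-y\rangle$, we get
\[
\frac d{ds}|v-y|\le(C+o(1))|v-y|+o(1),
\]
with $C$ independent of $y$. The derivative $\xi$ solves $\partial_s\xi+Q(g_\delta+\delta v,\xi)+\delta\nu A\xi=0$. By Ladyzhenskaya's inequality,
\[
\delta|\langle B(\xi,v),\xi\rangle|\le\delta\nu\|\xi\|_1^2+C\delta\|v\|_1^2|\xi|^2 .
\]
So the propagators of this equation are bounded uniformly in $\delta$, for bounded $v(0)$. A smooth solution $y$ of the limit equation solves it with an error whose $L^1(0,1;H)$ norm is at most $C_y\delta\int\|v\|_1ds+o(1)=o(1)$. Smooth fields are dense in $H$. Hence both $v(1)$ and $\xi(1)$ converge, uniformly for initial data in compact sets. \qed

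\subsection{Proof of Lemma \ref{decay}}
We include a short argument for this part of the theory of \cite{FS87}. The map $B$ is bounded from $H_2\times H_2$ to $H_1$, and $e^{-\nu tA}$ has norm at most $C(1+t^{-1/2})e^{-\nu t}$ from $H_1$ to $H_2$. By the contraction principle, for $u_0$ in a small ball of the complexification of $H_2$, the solution is holomorphic in $u_0$ and satisfies $\|u(t)\|_2\le Ce^{-\nu t}\|u_0\|_2$.

Let $E_1$ be the projection onto the modes $|k|=1$, and set
\begin{equation}\label{pidef}
\pi(u_0)=E_1u_0-\int_0^\infty e^{\nu s}E_1B(u(s),u(s))\,ds .
\end{equation}
Duhamel's formula gives $e^{\nu t}E_1u(t)-\pi(u_0)=O(e^{-\nu t})$. The other modes have $|k|^2\ge2$, so $(1-E_1)u(t)=O((1+t)e^{-2\nu t})$. Cauchy's estimates give the same bounds for the derivatives on a smaller ball.

By (F2), for large $t_0$ the map $S_{t_0}$ sends a given bounded subset of $H$ into this ball. So $\pi=e^{\nu t_0}\pi\circ S_{t_0}$ extends smoothly to $H$ and satisfies \eqref{asym}. The identity $R\circ S_t=e^{-\nu t}R$ follows from \eqref{asym}. Inserting $u(s)=e^{-\nu sA}u_0+O(\|u_0\|_2^2e^{-\nu s})$ in \eqref{pidef} gives \eqref{R2} on $H_2$, and then on $H$ by continuity. \qed

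\begin{thebibliography}{99}
\bibitem{AS06} A. Agrachev and A. Sarychev, Controllability of 2D Euler and Navier--Stokes equations by degenerate forcing, Comm. Math. Phys. 265 (2006).
\bibitem{BT73} C. Bardos and L. Tartar, Sur l'unicit\'e r\'etrograde des \'equations paraboliques et quelques questions voisines, Arch. Rational Mech. Anal. 50 (1973).
\bibitem{BBP22a} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations, Invent. Math. 227 (2022).
\bibitem{BBP22b} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, Lagrangian chaos and scalar advection in stochastic fluid mechanics, J. Eur. Math. Soc. 24 (2022).
\bibitem{BBP23} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, Lower bounds on the Lyapunov exponents of stochastic differential equations, Proceedings of the ICM 2022.
\bibitem{BP24} J. Bedrossian and S. Punshon-Smith, Chaos in stochastic 2d Galerkin--Navier--Stokes, Comm. Math. Phys. 405 (2024).
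\bibitem{BFY99} L. Belenkaya, S. Friedlander and V. Yudovich, The unstable spectrum of oscillating shear flows, SIAM J. Appl. Math. 59 (1999).
\bibitem{BXY17} A. Blumenthal, J. Xue and L.-S. Young, Lyapunov exponents for random perturbations of some area-preserving maps including the standard map, Ann. of Math. 185 (2017).
\bibitem{CF88} P. Constantin and C. Foias, Navier--Stokes Equations, University of Chicago Press, 1988.
\bibitem{DD08} G. Da Prato and A. Debussche, 2D stochastic Navier--Stokes equations with a time-periodic forcing term, J. Dynam. Differential Equations 20 (2008).
\bibitem{FS87} C. Foias and J.-C. Saut, Linearization and normal form of the Navier--Stokes equations with potential forces, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 4 (1987).
\bibitem{FT89} C. Foias and R. Temam, Gevrey class regularity for the solutions of the Navier--Stokes equations, J. Funct. Anal. 87 (1989).
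\bibitem{HM06} M. Hairer and J. C. Mattingly, Ergodicity of the 2D Navier--Stokes equations with degenerate stochastic forcing, Ann. of Math. 164 (2006).
\bibitem{HM08} M. Hairer and J. C. Mattingly, Spectral gaps in Wasserstein distances and the 2D stochastic Navier--Stokes equations, Ann. Probab. 36 (2008).
\bibitem{HPRY} M. Hairer, S. Punshon-Smith, T. Rosati and J. Yoo, Lower bounds on the top Lyapunov exponent for linear PDEs driven by the 2D stochastic Navier--Stokes equations, Duke Math. J.
\bibitem{HR} M. Hairer and T. Rosati, Spectral gap for projective processes of linear SPDEs, Comm. Amer. Math. Soc. 5 (2025).
\bibitem{KH95} A. Katok and B. Hasselblatt, Introduction to the Modern Theory of Dynamical Systems, Cambridge University Press, 1995.
\bibitem{KS12} S. Kuksin and A. Shirikyan, Mathematics of Two-Dimensional Turbulence, Cambridge University Press, 2012.
\bibitem{LLL26} Z. Lian, R. Liu and K. Lu, Unique ergodicity for the projective process of the 2D Navier--Stokes equation with nondegenerate noise, arXiv:2608.18075.
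\bibitem{LL21} R. Liu and K. Lu, Statistical properties of 2D stochastic Navier--Stokes equations with time-periodic forcing and degenerate stochastic forcing, arXiv:2105.00598.
\bibitem{LL22} R. Liu and K. Lu, Exponential mixing and limit theorems of quasi-periodically forced 2D stochastic Navier--Stokes equations in the hypoelliptic setting, arXiv:2205.14348.
\bibitem{LWY13} K. Lu, Q. Wang and L.-S. Young, Strange attractors for periodically forced parabolic equations, Mem. Amer. Math. Soc. 224 (2013).
\bibitem{Mat99} J. C. Mattingly, Ergodicity of 2D Navier--Stokes equations with random forcing and large viscosity, Comm. Math. Phys. 206 (1999).
\bibitem{MS61} L. D. Meshalkin and Ya. G. Sinai, Investigation of the stability of a stationary solution of a system of equations for the plane movement of an incompressible viscous liquid, J. Appl. Math. Mech. 25 (1961).
\bibitem{Ply74} R. V. Plykin, Sources and sinks of A-diffeomorphisms of surfaces, Mat. Sb. 94 (1974).
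\bibitem{Pol02} P. Pol\'a\v{c}ik, Parabolic equations: asymptotic behavior and dynamics on invariant manifolds, Handbook of Dynamical Systems, Vol. 2, North-Holland, 2002.
\bibitem{PR26} S. Punshon-Smith and T. Rosati, Unique ergodicity of projective cocycles over the 2D stochastic Navier--Stokes equations, arXiv:2609.01697.
\bibitem{RT71} D. Ruelle and F. Takens, On the nature of turbulence, Comm. Math. Phys. 20 (1971).
\bibitem{TdL22} F. Torres de Lizaur, Chaos in the incompressible Euler equation on manifolds of high dimension, Invent. Math. 228 (2022).
\bibitem{Vak21} S. Vakulenko, Strange attractors for Oberbeck--Boussinesq model, J. Dynam. Differential Equations 33 (2021).
\end{thebibliography}

\end{document}
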